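# Zariski-dense surface subgroups in all rank-one lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice in $\mathrm{SO}(n,1)$, $n\ge 3$, contains a Zariski-dense convex cocompact surface subgroup. The same holds in every rank-one simple Lie group not locally isomorphic to $\mathrm{SL}_2(\mathbb R)$, and the subgroups can be taken arbitrarily close to Fuchsian. The method also gives surface subgroups in all uniform lattices of noncompact simple Lie groups.

## 1. Introduction

A *surface group* is the fundamental group of a closed hyperbolic surface. For each $n\ge3$, Douba [Do] exhibited a nonuniform arithmetic lattice in $\mathrm{SO}(n,1)$ with a Zariski-dense surface subgroup. He recorded the expectation that every lattice in $\mathrm{SO}(n,1)$ has one. The best previous results known to us are as follows.

- For $n=3$ the expectation holds, by Cooper–Long–Reid [CLR] and Kahn–Marković [KM]. In the cusped case, quasi-Fuchsian examples were constructed in [MZ, BC, CF], and nearly Fuchsian ones by Kahn–Wright [KW].
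- Surface subgroups of *uniform* rank-one lattices were constructed by Hamenstädt [Ha] and, for $\mathrm{SO}(2n,1)$, by Kahn–Rao [KR].
- Edelman-Muñoz and Zshornack [EZ] found Zariski-dense surface subgroups in all nonuniform *arithmetic* lattices of $\mathrm{SO}(n,1)$, $n\geq4$. Their subgroups, like Douba's, contain parabolics.

We prove the expectation in full, and in a stronger form.

**Theorem A.** *Let $\mathbb X$ be a rank-one symmetric space of noncompact type and dimension at least $3$, scaled to have maximal sectional curvature $-1$. Let $\Gamma$ be any lattice in $G=\mathrm{Isom}(\mathbb X)^0$, and let $0<\varepsilon<1$. There are a torsion-free cocompact Fuchsian group $\pi'$, points $o\in\mathbb H^2$ and $p\in\mathbb X$, and a homomorphism $\varphi:\pi'\to\Gamma$ with Zariski-dense image, such that*
$$(1-\varepsilon)\,d(o,\gamma o)\le d(p,\varphi(\gamma)p)\le(1+\varepsilon)\,d(o,\gamma o)\qquad(\gamma\in\pi').$$
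*In particular, $\Gamma$ contains a Zariski-dense convex cocompact surface subgroup.*

By passing to torsion-free subgroups of finite index, the theorem applies to all lattices in $\mathrm{SO}(n,1)$ for $n\ge3$, in $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$ for $n\ge2$, and in $F_4^{-20}$. It is new in three respects.

1. It settles the remaining case of $\mathrm{SO}(n,1)$: nonuniform nonarithmetic lattices with $n\ge4$.
2. For all nonuniform lattices the subgroups are nearly Fuchsian and have no parabolics. The existence of surface subgroups without parabolics in all cusped hyperbolic $n$-manifolds was anticipated in [HRW].
3. It covers all nonuniform lattices in the other rank-one groups.

The proof also gives the following result, in which we do not claim Zariski density.

**Theorem B.** *Every uniform lattice in a connected noncompact simple Lie group with trivial center contains a surface subgroup.*

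In higher rank this was known under the flip assumption of Kahn–Labourie–Mozes [KLM], and for $\mathrm{PSL}_n(\mathbb R)$ with $n\ge4$ by Luo–Yu [LY]. The case of $\mathrm{SL}_3(\mathbb R)$ answers the first part of [LY, Question 1.2].

**Method.** We use none of the surface subgroup theorems above. Take simple curves $a,b$ on a closed surface that cross once, and bend a representation at random along the lifts of $b$. The lifts of $a$ and $b$ cross in the pattern of a forest. Hence the bending parameters seen along a lift of $a$ may be given any stationary law with the correct one-step marginal. We choose a law under which many lifts of $a$ close up in $\Gamma\backslash G$ (§§3–4). Cutting along these lifts reduces the problem to finitely many linear gluing equations, which the invariant measure solves (§5).

The framework of perturbations, the use of an invariant measure to solve gluing equations, and the convexity argument that handles cusps come from Bowen's work on free subgroups of lattices [Bo]. Bowen asks there about the analogue for surface groups. The gluing argument is also related to Woodhouse's proof of Leighton's theorem [Wo]. Bending goes back to Thurston and Johnson–Millson [JM].

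## 2. Perturbations

Throughout, $G$ is a connected noncompact simple Lie group with trivial center and Lie algebra $\mathfrak g$. Its Zariski topology comes from the adjoint representation. We fix a lattice $\Gamma<G$, put $X=\Gamma\backslash G$, and let $m$ be the invariant probability measure on $X$.

For each simple restricted root $\lambda$, choose an $\mathfrak{sl}_2$-triple $(\mathsf h_\lambda,\mathsf e_\lambda,\mathsf f_\lambda)$, where $\mathsf h_\lambda$ is the coroot, $\mathsf e_\lambda\in\mathfrak g_\lambda$ and $\mathsf f_\lambda\in\mathfrak g_{-\lambda}$. Let $\mathsf h=\sum c_\lambda\mathsf h_\lambda$ be the element on which every simple root equals $2$. Differences of simple roots are not roots, so $(\mathsf h,\sum\mathsf e_\lambda,\sum c_\lambda\mathsf f_\lambda)$ is an $\mathfrak{sl}_2$-triple. All eigenvalues of $\operatorname{ad}\mathsf h$ are even, so the triple defines an embedding
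$$\iota:\mathrm{PSL}_2(\mathbb R)\to G.$$
In rank one, $\iota$ comes with an equivariant totally geodesic isometric embedding $\mathbb H^2\subset\mathbb X$.

Let $\Sigma=\pi\backslash\mathbb H^2$ be a closed oriented hyperbolic surface of genus $J\ge2$, with
$$\pi=\Big\langle a_1,b_1,\dots,a_J,b_J\ \Big|\ \prod_i[a_i,b_i]\Big\rangle,\qquad [x,y]=x^{-1}y^{-1}xy .$$
Let $\mathcal S$ be this generating set. Put $a=a_1$, $b=b_1$ and $\rho_0=\iota|_\pi$. Give $\Sigma$ the one-vertex cell structure of the presentation, isotoped so that the edge $a$ is a simple closed geodesic $\alpha$. The vertices in $\mathbb H^2$ are the points $\gamma o$, where $o$ lies on the axis $\tilde\alpha$ of $a$. Put $|\gamma|=d(o,\gamma o)$ and $\Delta=\operatorname{diam}\Sigma$.

Let $\rho:\pi\to G$ be a homomorphism and $U$ a neighborhood of $1$ in $G$. A *$U$-perturbation* of $\rho$ is a map $F:\pi\to G$ with
$$F(\gamma)^{-1}F(\gamma s)\in U\rho(s)\qquad(\gamma\in\pi,\ s\in\mathcal S).$$
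It is *$\Gamma$-periodic* if there are a finite-index subgroup $\pi'<\pi$ and a homomorphism $\varphi:\pi'\to\Gamma$ with $F(\gamma'\gamma)=\varphi(\gamma')F(\gamma)$ for all $\gamma'\in\pi'$ and $\gamma\in\pi$. For each fixed $\gamma_0\in\pi$,
$$F(\gamma)^{-1}F(\gamma\gamma_0)\to\rho(\gamma_0)\quad\text{as $U$ shrinks, uniformly in $F$ and $\gamma$.}\tag{1}$$

Let $Z$ be the centralizer of $\rho(b)$, with Lie algebra $\mathfrak z$. Call $\rho$ *flexible* if, for some $k$,
$$\mathfrak z+\operatorname{Ad}\rho(a)\,\mathfrak z+\dots+\operatorname{Ad}\rho(a)^{k-1}\mathfrak z=\mathfrak g.\tag{2}$$

**Lemma 1.** *In every genus $J\geq 2$, the metric on $\Sigma$ can be chosen so that $\rho_0$ is flexible.*

*Proof.* As a $\mathrm{PSL}_2(\mathbb R)$-module, $\mathfrak g$ is a sum of spaces of binary forms of even degrees $2j$. Choose coordinates in which $a$ is diagonal and the axes of $a$ and $b$ cross at $i$, at angle $\psi$. Then $b$ fixes the form $P=u^2+2\kappa uv-v^2$, where $\kappa=\pm\cot\psi$. So $\mathfrak z$ contains the vector $P^j$ of each summand.

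Each of the $2j+1$ coefficients of $P^j$ is a nonzero polynomial in $\kappa$. Twisting along $\alpha$ varies $\psi$ through an interval, so we can make all these coefficients nonzero. The monomials are eigenvectors of $a$ with distinct eigenvalues. Hence $P^j$ is a cyclic vector for $a$ in its summand, which gives (2). ∎

We fix such a metric.

**Lemma 2.** *Suppose $G$ has rank one, and let $0<\varepsilon<1$. There is an open neighborhood $U_\varepsilon$ of $1$ such that every $U_\varepsilon$-perturbation $F$ of $\rho_0$ satisfies*
$$\big|d(F(\gamma)o,F(\gamma')o)-d(\gamma o,\gamma'o)\big|\le\varepsilon\, d(\gamma o,\gamma'o)\qquad(\gamma,\gamma'\in\pi).$$

*Proof.* Choose $\delta$ so that Gromov products in $\mathbb X$ satisfy $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$. Put $C=2\Delta+1$ and fix $R>(5C+2\delta)/\varepsilon$. By (1), choose $U_\varepsilon$ so that whenever $d(\gamma o,\gamma'o)\le4R+2\Delta$, the required inequality holds and its left side is at most $1$.

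Now suppose $l=d(\gamma o,\gamma'o)\ge R$. Divide $[\gamma o,\gamma'o]$ into $n$ equal parts of length in $[R,2R]$. Choose $\gamma_io$ within $\Delta$ of the division points, with $\gamma_0=\gamma$ and $\gamma_n=\gamma'$, and put $y_i=F(\gamma_i)o$. Then
$$|d(y_i,y_{i+1})-l/n|\le C,\qquad (y_{i-1}|y_{i+1})_{y_i}\le2C.$$
By induction, $(y_0|y_{i+1})_{y_i}\le2C+\delta$. Indeed, this bound for $i-1$ gives
$$(y_0|y_{i-1})_{y_i}=d(y_{i-1},y_i)-(y_0|y_i)_{y_{i-1}}>2C+\delta,$$
and the hyperbolicity inequality then gives the bound for $i$. Summing, $|d(y_0,y_n)-l|\le n(5C+2\delta)\le\varepsilon l$. ∎

Call $\rho$ *$\varepsilon$-close* if $\rho(s)\in U_\varepsilon\rho_0(s)$ for all $s\in\mathcal S$. For small $U$, Lemma 2 then applies to every $U$-perturbation $F$ of $\rho$. By the Morse lemma, $\gamma o\mapsto F(\gamma)o$ extends to a topological embedding $\partial F:\partial\mathbb H^2\to\partial\mathbb X$.

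**Theorem 3.** *Let $\rho$ be flexible. Suppose that either $\Gamma$ is uniform, or $G$ is as in Theorem A and $\rho$ is $\varepsilon$-close for some $\varepsilon\le1/5$. Then $\rho$ has a $\Gamma$-periodic $U$-perturbation for every $U$.*

We prove this in §§3–6.

## 3. Periodic trajectories of a random walk

Let $\rho$ be flexible, and put $A=\rho(a)$ and $B=\rho(b)$. For $z_t\in Z$ define
$$\Psi_L(z_0,\dots,z_{L-1})=z_0A\,z_1A\cdots z_{L-1}A .$$
By (2), $\Psi_k$ is a submersion at $(1,\dots,1)$. Let $V$ be any relatively compact open neighborhood of $1$ in $Z$ such that $\Psi_k$ is a submersion on $V^k$. Let $\nu$ be the normalized restriction to $V$ of a Haar measure of $Z$, and put $\mu=m\times\nu$.

For $L\ge k$, the map $\Psi_L$ is a submersion on $V^L$. So its image $O_L$ is open, and $(\Psi_L)_*\nu^L$ is absolutely continuous, with density bounded away from zero on compact subsets of $O_L$.

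A *trajectory* is a sequence $(x_t,z_t)_{t\in\mathbb Z}$ in $X\times V$ with $x_{t+1}=x_tz_tA$. Its terms are called *steps*.

**Lemma 4.** *There is an integer $q\geq 1$ with the following property. For every compact $K\subset X$ there is a finite shift-invariant measure $\eta$ on trajectories such that:*

1. *$\eta$ is concentrated on trajectories that have a common period and stay in a common compact subset of $X$;*
2. *the $(x_0,z_0)$-marginal of $\eta$ is $h\mu$, where $0\le h\le1$ everywhere and $h\ge1/q$ on $K\times V$.*

It will be important that $q$ does not depend on $K$.

*Proof.* Let $\mathbb P$ be the law of the trajectory for which $x_0$ has law $m$ and the $z_t$, $t\in\mathbb Z$, have law $\nu$, all independently. It is shift-invariant because $m$ is $G$-invariant.

*Step 1: a set on which paths can be joined.* Choose a symmetric open neighborhood $E$ of $1$ with $EA^kE\subset O_k$, and fix $x_*\in X$. By Poincaré recurrence, $x_*EA^L$ meets $x_*E$ for some positive multiple $L$ of $k$. Thus $x_*g=x_*$ for some $g\in EA^LE\subset O_L$.

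Choose an open neighborhood $E_1$ of $1$ such that $E_1^{-1}gE_1$ is relatively compact in $O_L$, and put $D=x_*E_1$. For every $y\in D$ we have $D\subset yE_1^{-1}gE_1$. Therefore, for some $c>0$,
$$\text{the $\mathbb P$-law of }(x_0,x_L)\ \ge\ c\;m|_D\times m|_D.\tag{3}$$

*Step 2: every starting point leads to $D$.* Let $u(x)$ be the probability, starting from $x_0=x$, that $x_t\in D$ for infinitely many $t>0$. Then $u(x)=\int u(xzA)\,d\nu(z)$. This writes $u\in L^2(m)$ as an average of translates that have the same norm as $u$. By strict convexity and continuity, $u$ is fixed in $L^2(m)$ by every element of $VA$.

The group generated by $VA$ contains the open set $O_k$, so it equals $G$. Hence $u$ is almost everywhere constant. Poincaré recurrence for $\mathbb P$ shows that the constant is $1$. Since the $k$-step law is absolutely continuous, $u(x)=1$ for *every* $x$. The same argument applies in negative time.

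For $(x,z)\in X\times Z$, let $h_N(x,z)$ be the probability, starting from $(x_0,z_0)=(x,z)$, that there are $i\le0<j$ with $j-i\le N$ and $x_i,x_j\in D$. These functions increase pointwise to $1$. They are lower semicontinuous by Fatou's lemma, since $D$ is open. By compactness of $K\times\overline V$, we can fix $N$ with $h_N>1/2$ on $K\times V$.

*Step 3: closing excursions.* Let $T$ be the first positive time with $x_T\in D$. Restrict $\mathbb P$ to the event $\{x_0\in D,\ T\le N\}$, and consider the path $(x_t,z_t)_{0\le t<T}$. By shift invariance,
$$\sum_{t\ge0}\mathbb P\big(x_0\in D,\ t<T\le N,\ (x_t,z_t)\in\cdot\,\big)=h_N\mu.\tag{4}$$
The distribution of the initial point $x_0$ is at most $m|_D$. So is that of the endpoint $x_T$: for different $n$, the events $\{x_0\in D,\ T=n\}$ become disjoint after shifting time $n$ to time $0$.

Choose $w\in D$ independently, with law $m|_D/m(D)$. Append a path of length $L$ from $x_T$ to $w$, and then one of length $L$ from $w$ to $x_0$. Sample each from $\mathbb P$ conditioned on its two endpoints. In both cases the pair of endpoints has distribution at most $m(D)^{-1}\,m|_D\times m|_D$. By (3), the conditioning is therefore defined almost surely, and each appended step has distribution at most $(c\,m(D))^{-1}\mu$.

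We now have a finite measure on loops through $D$ of length at most $N+2L$. Extend each loop periodically, and sum over all choices of one step of the loop as time $0$. The resulting measure is shift-invariant and satisfies (1) of the lemma. By (4), its $(x_0,z_0)$-marginal has density with respect to $\mu$ between $h_N$ and
$$C_0=1+\frac{2L}{c\,m(D)}.$$
The constant $C_0$ does not depend on $K$ or $N$. Divide the measure by $C_0$, and take $q\ge2C_0$. ∎

## 4. An invariant random perturbation

In this section, actions are measure-preserving right actions on standard probability spaces. We discard invariant null sets when needed. The next lemma is the usual construction of a Markov chain indexed by a tree.

**Lemma 5.** *Let $\Lambda=\Lambda_1*_C\Lambda_2$ be countable. Let $\Lambda_i$ act on $\Omega_i$ and let $C$ act on $\Omega_0$. Let $p_i:\Omega_i\to\Omega_0$ be measure-preserving and $C$-equivariant, for $i=1,2$. Then there are an action of $\Lambda$ on a space $\Omega$ and measure-preserving $\Lambda_i$-equivariant maps $r_i:\Omega\to\Omega_i$ with $p_1r_1=p_2r_2$.*

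*Proof.* Let $\Omega$ consist of the pairs of maps $\xi_i:\Lambda\to\Omega_i$ with $p_1\xi_1=p_2\xi_2$ and $\xi_i(\gamma\lambda)=\xi_i(\gamma)\lambda$ for $\lambda\in\Lambda_i$. Define $(\xi_i\cdot\gamma)(\gamma')=\xi_i(\gamma\gamma')$ and $r_i(\xi_1,\xi_2)=\xi_i(1)$. It remains to construct the measure.

To a vertex $\gamma\Lambda_i$ of the Bass–Serre tree, attach the space of equivariant maps $\gamma\Lambda_i\to\Omega_i$. Evaluation at any point identifies it with $\Omega_i$, and the resulting measure does not depend on the point. Attach a copy of $\Omega_0$ to each edge $\gamma C$ in the same way. The $p_i$ give measure-preserving maps from vertex spaces to adjacent edge spaces. A point of $\Omega$ is a compatible choice of values at all vertices.

Sample the value at a root vertex. Moving outward, sample each new vertex value conditionally on the value at its incoming edge. The law does not change when the root moves across an edge. Indeed, both procedures amount to sampling that edge value first, and then the two sides conditionally independently. The law is therefore $\Lambda$-invariant, and it has the correct marginal at every vertex. ∎

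**Proposition 6.** *Let $V$ and $q$ be as in §3, and let $K_0\subset X$ be compact. There are an action of $\pi$ on a space $\Omega$, measurable maps $x:\Omega\to X$ and $z:\Omega\to V$, and an $a$-invariant measurable set $M\subset\Omega$, such that $x$ has law $m$ and the following hold.*

**(i)** *There is a map $\sigma:\Omega\times\pi\to G$ with*
$$\sigma(\omega,\gamma\gamma')=\sigma(\omega,\gamma)\sigma(\omega\gamma,\gamma'),\qquad x(\omega\gamma)=x(\omega)\sigma(\omega,\gamma),$$
*such that $\sigma(\omega,a)=z(\omega)A$ and $\sigma(\omega,s)=\rho(s)$ for $s\in\mathcal S\setminus\{a\}$.*

**(ii)** *The trajectories $(x(\omega a^t),z(\omega a^t))_t$, for $\omega\in M$, have a common period and stay in a common compact subset of $X$.*

**(iii)** *If $x(\omega)\in K_0$, then $\omega b^j\in M$ for some $0\le j<q$.*

*Proof.* Apply Lemma 4 to $K=\bigcup_{0\le j<q}K_0B^j$, obtaining $\eta$ and $h$.

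*The action of $a$.* The maps $(x,z)\mapsto x$ and $(x,z)\mapsto xzA$ push $\mu$ to the same measure. They also push $h\mu$ to the same measure, since $\eta$ is shift-invariant. So the same holds for $(1-h)\mu$. Consequently there is a shift-invariant measure $\eta'$ on trajectories with one-step marginal $(1-h)\mu$. Namely, take the stationary Markov chain that samples $z_t$ from $(1-h)\mu$ conditioned on $x_t$.

Form the disjoint union of the measure spaces of $\eta$ and $\eta'$. It has total mass $1$. Call the points of the first part *marked*. Add variables $\theta_t\in[0,1)$ that are independent given the trajectory and its mark. Take $\theta_t$ uniform on $[0,h(x_t,z_t))$ in the marked case, and uniform on $[h(x_t,z_t),1)$ otherwise.

Let $a$ act by the shift on the resulting space $\Omega_a$. By construction, $(x_0,z_0,\theta_0)$ has law $m\times\nu\times\mathrm{Leb}$, and
$$\text{a point is marked}\iff\theta_0<h(x_0,z_0).\tag{5}$$

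*The action of $b$.* Give $\Omega_b=X\times V\times[0,1)$ the measure $m\times\nu\times\mathrm{Leb}$, and put
$$(x,z,\theta)\,b=(xB,\ z,\ \theta+1/q \bmod 1).$$
Apply Lemma 5 to the free group $\Pi_1=\langle a\rangle*\langle b\rangle$, with $\Omega_0=\Omega_b$, $p_1=(x_0,z_0,\theta_0)$ and $p_2=\mathrm{id}$. We obtain a $\Pi_1$-space with functions $x,z,\theta$ and an $a$-invariant marked set. They satisfy (5) and
$$x(\omega a)=x(\omega)z(\omega)A,\qquad x(\omega b)=x(\omega)B,$$
$$z(\omega b)=z(\omega),\qquad\theta(\omega b)=\theta(\omega)+1/q \bmod 1.$$

*Extension to $\pi$.* The formulas in (i) define a cocycle $\sigma$ for the free group $\Pi_1$. The element $z'=z(\omega a^{-1})=z(\omega a^{-1}b^{-1})$ commutes with $B$. Hence
$$\sigma(\omega,[a,b])=(z'A)^{-1}B^{-1}(z'A)B=\rho([a,b]).\tag{6}$$
So $x$ is equivariant for $C=\langle[a,b]\rangle$, where $C$ acts on $X$ through $\rho$.

Now $\pi=\Pi_1*_C\Pi_2$, where $\Pi_2=\langle a_2,b_2,\dots,a_J,b_J\rangle$. Let $\Pi_2$ act on $X$ through $\rho$, and apply Lemma 5 with $\Omega_0=\Omega_2=X$, $p_1=x$ and $p_2=\mathrm{id}$. This gives a $\pi$-space $\Omega$. Pull $x,z,\theta$ back to $\Omega$, and let $M$ be the preimage of the marked set.

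By (6), the cocycle defined on the generators is trivial on the relator. This proves (i). Property (ii) comes from Lemma 4. For (iii), choose $0\le j<q$ with $\theta(\omega b^j)<1/q$. Since $x(\omega b^j)=x(\omega)B^j\in K$, statement (5) shows that $\omega b^j\in M$. ∎

## 5. A closing lemma

Let $Y$ be a countable, locally finite $2$-complex with a combinatorial map $Y\to\Sigma$. Thus open cells map homeomorphically onto open cells. A *lift* is a continuous map $f:\mathbb H^2\to Y$ whose composition with $Y\to\Sigma$ is the universal covering.

A *line* is a translate $\gamma\tilde\alpha$ with $\gamma\in\pi$. Since $\alpha$ is a simple closed geodesic, the lines are pairwise ultraparallel and form a locally finite family. The group $\pi$ acts on lifts and on sets of lines.

**Proposition 7.** *Suppose there is a $\pi$-invariant probability measure on pairs $(f,\mathcal L)$, where $f$ is a lift and $\mathcal L$ is a set of lines. Suppose that, for some constant $W>0$, almost surely:*

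**(a)** *whenever $\gamma\tilde\alpha\in\mathcal L$, the map $f\circ\gamma|_{\tilde\alpha}$ belongs to a fixed finite set;*

**(b)** *every component of $\{y\in\mathbb H^2: d(y,\bigcup\mathcal L)>W\}$ is bounded.*

*Then some lift is invariant under a finite-index subgroup of $\pi$.*

*Proof.* **Step 1: cutting the plane into compact tiles.** We use the spine of $\mathcal L$, as in [BE]. Fix a pair satisfying (a) and (b), and put $r(y)=d(y,\bigcup\mathcal L)$.

The bisector of two ultraparallel geodesics is a geodesic, and the distance to them is convex and proper along it. So the Voronoi cell of each line of $\mathcal L$ is a locally finite intersection of half-planes. The boundaries of these cells form a locally finite geodesic graph $S$, whose vertices are the points with at least three nearest lines.

By (b), there is no geodesic ray along which $r\to\infty$. Hence every edge of $S$ is compact, and every ray leaving a line of $\mathcal L$ perpendicularly reaches $S$. Call the segment from the line to the first point of $S$ a *rib*. The ribs ending on a given edge sweep out two compact quadrilaterals, and these quadrilaterals tile $\mathbb H^2$.

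For each edge $e$ that meets $\{r<W+1\}$, take the midpoint of the segment $e\cap\{r\le W+1\}$. The two ribs ending there form a *cut*. A cut is an arc joining two lines of $\mathcal L$ and perpendicular to both. Distinct cuts in the closure of one component of $\mathbb H^2\setminus\bigcup\mathcal L$ are disjoint. Divide the plane along $\mathcal L$ and all cuts, and call the closed pieces *tiles*. This construction is $\pi$-equivariant.

Each tile is compact. To see this, remove the chosen midpoints from $S$. A tile is the union of the ribs over the closure of one remaining component. That component consists of a connected subgraph of vertices and uncut edges, together with parts of adjacent cut edges. Uncut edges lie in $\{r\geq W+1\}$. So the subgraph is a single vertex or a connected subset of $\{r>W\}$, and by (b) it is finite. Thus a tile is a compact polygon whose boundary alternates between cuts and segments of lines of $\mathcal L$.

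Only finitely many cuts are possible modulo $\pi$, even as $\mathcal L$ varies. Indeed, there are finitely many orbits of pairs of lines at distance at most $2W+2$. For such a pair, let $I$ be the compact part of the bisector within distance $W+1$ of the pair. The segment $e\cap\{r\le W+1\}\subset I$ depends only on which of the finitely many lines within $W+1$ of $I$ belong to $\mathcal L$.

**Step 2: the gluing equations.** Fix a point of $\alpha$ that is not the image of an endpoint of any possible cut. Its preimages on lines of $\mathcal L$ are called *flags*. Decorate the objects as follows.

- A flag carries the restriction of $f$ to its whole line.
- A cut carries the restriction of $f$ to the cut and to the two whole lines at its ends.
- A tile carries the restriction of $f$ to the tile and to the whole lines of $\mathcal L$ along its boundary.

A *type* is a $\pi$-orbit of decorated objects. All these objects have trivial stabilizers, since $\pi$ is discrete and torsion-free. There are countably many tile types. There are finitely many flag types, by (a). There are also finitely many cut types, by (a), Step 1 and the local finiteness of $Y$. Label the two sides of each possible flag or cut by $+$ and $-$, equivariantly.

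For a type $\tau$, let $w(\tau)$ be the probability that a given representative occurs in the random decorated tiling. By invariance, it does not depend on the representative. For a flag or cut type $\beta$ and a tile type $\tau$, let $n^\pm(\beta,\tau)$ count the objects of type $\beta$ on the boundary of a tile of type $\tau$ that have the tile on their $\pm$ side.

An occurring flag or cut has exactly one tile on each side. Therefore
$$\sum_\tau n^+(\beta,\tau)\,w(\tau)=w(\beta)=\sum_\tau n^-(\beta,\tau)\,w(\tau).$$
The integer vectors $v(\tau)=(n^+(\beta,\tau)-n^-(\beta,\tau))_\beta$ lie in a finite-dimensional space, and $\sum_\tau w(\tau)v(\tau)=0$ with absolute convergence.

Consider only tile types with $w(\tau)>0$. The convex cone generated by their vectors equals their linear span. Otherwise some nonzero functional on the span would be nonnegative on every $v(\tau)$, and the relation would force it to vanish on all of them.

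In particular, $-v(\tau_0)$ is a finite nonnegative combination of the $v(\tau)$, for any such type $\tau_0$. The vectors are integral, so there are nonnegative integers $k_\tau$, finitely many of them nonzero and not all zero, with
$$\sum_\tau k_\tau v(\tau)=0.\tag{7}$$

**Step 3: gluing along cuts.** Take $k_\tau$ copies of a tile of each type $\tau$. By (7), their cuts can be paired so that paired cuts have the same type and have their tiles on opposite sides. Glue each pair by the corresponding element of $\pi$.

The angles add to $2\pi$ at interior points of a cut, and two right angles meet at each end. So the result is a compact hyperbolic surface $\Sigma_1$ with geodesic boundary, possibly disconnected. It has a local isometry to $\Sigma$, and the decorations give a continuous lift of this map to $Y$.

Each boundary circle covers $\alpha$ with some degree $d$, and has $\Sigma_1$ on its $+$ side or its $-$ side. Cuts record $f$ on whole lines, so the line decorations agree all along the circle. Its successive flags therefore run through one orbit $\mathcal O$ of flag types under the shift by $a$, and each type in $\mathcal O$ appears $d/|\mathcal O|$ times. By the flag equations in (7), for each $\mathcal O$ the total degree of the $+$ circles equals that of the $-$ circles.

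**Step 4: gluing the boundary.** Let $d_*$ be a large common multiple of the boundary degrees. Cap each circle of degree $d$ by a disc with a cone point of order $d_*/d$. Each component of $\Sigma_1$ has negative Euler characteristic. So for large $d_*$ the capped orbifolds are hyperbolic, and by Selberg's lemma they have finite manifold covers.

Remove the preimages of the discs. Then take enough copies of each cover that the total degree is the same over every component of $\Sigma_1$. We obtain a finite cover $\Sigma_2\to\Sigma_1$ in which every boundary circle has degree $d_*$ over $\alpha$. For each $\mathcal O$ there are now equally many $+$ and $-$ circles.

Glue these circles in pairs by isomorphisms of covers of $\alpha$ that preserve flag types. The maps to $Y$ agree on glued circles. We obtain a closed surface with a local isometry to $\Sigma$ that lifts to $Y$. Any component is a finite cover $\pi'\backslash\mathbb H^2$ of $\Sigma$. The composite $\mathbb H^2\to\pi'\backslash\mathbb H^2\to Y$ is the required lift. ∎

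## 6. Proof of Theorem 3

We may assume that $U$ is relatively compact. In the nonuniform case, we also shrink $U$ so that every $U$-perturbation of $\rho$ satisfies the estimate of Lemma 2 with $\varepsilon\le1/5$. Choose $V$ as in §3, and a symmetric open neighborhood $E$ of $1$ in $G$, so small that
$$EV\rho(s)E\subset U\rho(s)\qquad(s\in\mathcal S).$$

**The complex.** Choose a locally finite subset $\mathcal N_0\subset X$ with $\mathcal N_0E=X$, and let $\mathcal N\subset G$ be its preimage. Fix a $\Gamma$-equivariant Borel map $G\to\mathcal N$, $g\mapsto\hat g$, with $\hat g\in gE$.

Let $\tilde Y$ have vertex set $\mathcal N$, with an edge labelled $s\in\mathcal S$ from $g$ to $g'$ whenever $g^{-1}g'\in U\rho(s)$. Attach a $2$-cell along every closed edge path that spells the relator of $\pi$. This complex is locally finite, and $\Gamma$ permutes its cells freely. So $\tilde Y\to Y:=\Gamma\backslash\tilde Y$ is a principal $\Gamma$-covering. The labels define a combinatorial map $Y\to\Sigma$.

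It suffices to find a lift $\mathbb H^2\to Y$ invariant under a finite-index subgroup $\pi'$. Such a map lifts further to $\tilde Y$, equivariantly for some homomorphism $\varphi:\pi'\to\Gamma$. Its values at the vertices $\gamma o$ then form a $\Gamma$-periodic $U$-perturbation.

**The random pair.** Apply Proposition 6, with a compact set $K_0$ specified below. For $\omega\in\Omega$, choose $g\in G$ with $\Gamma g=x(\omega)$, and put $F_\omega(\gamma)=g\,\sigma(\omega,\gamma)$. Both $F_\omega$ and $\gamma\mapsto\widehat{F_\omega(\gamma)}$ are $U$-perturbations.

The latter defines a combinatorial map $\mathbb H^2\to\tilde Y$. Its projection $f_\omega:\mathbb H^2\to Y$ is a lift that does not depend on $g$. Put
$$\mathcal L_\omega=\{\gamma\tilde\alpha:\omega\gamma\in M\}.$$
Since $M$ is $a$-invariant, the condition $\omega\gamma\in M$ depends only on the line $\gamma\tilde\alpha$. We have $f_{\omega\gamma}=f_\omega\circ\gamma$ and $\mathcal L_{\omega\gamma}=\gamma^{-1}\mathcal L_\omega$. So the law of $(f_\omega,\mathcal L_\omega)$ is $\pi$-invariant. It remains to check the hypotheses of Proposition 7.

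**Hypothesis (a).** The $t$-th edge of $f_\omega|_{\tilde\alpha}$ is determined by $(x(\omega a^t),z(\omega a^t))$. By Proposition 6(ii), for $\omega\in M$ these edge paths have a common period and lie in a common finite subcomplex of $Y$. There are finitely many such paths.

**Hypothesis (b).** Put $W=\Delta+\max_{0\le j<q}|b^j|$, and let $\mathcal R_\omega$ be the set of points at distance more than $W$ from $\bigcup\mathcal L_\omega$. By Proposition 6(iii),
$$y\in\mathcal R_\omega\ \text{ and }\ d(y,\gamma o)\le\Delta\quad\Longrightarrow\quad x(\omega\gamma)\notin K_0.\tag{8}$$
If $\Gamma$ is uniform, take $K_0=X$. Then $\mathcal R_\omega$ is empty, and we are done.

Suppose $\Gamma$ is nonuniform. By [GR], there is a $\Gamma$-invariant family of disjoint open horoballs in $\mathbb X$, falling into finitely many orbits, on whose complement $\Gamma$ acts cocompactly. Let $\operatorname{ht}(\Gamma g)$ be the distance from $go$ to that complement. This is a proper function on $X$.

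Moving a distance $t$ into a horoball contracts horospherical volume by a factor at most $e^{-(\dim\mathbb X-1)t}$. Since $\dim\mathbb X\ge3$,
$$m\{\operatorname{ht}>t\}\le Ce^{-2t}.$$
Each $x(\omega\gamma)$ has law $m$. Also $\sum_{\gamma\in\pi}e^{-3|\gamma|/2}<\infty$, because $\#\{\gamma:|\gamma|\le t\}=O(e^t)$. By the Borel–Cantelli lemma, almost surely
$$\operatorname{ht}(x(\omega\gamma))\le\tfrac34|\gamma|\quad\text{for all but finitely many }\gamma.\tag{9}$$

We claim that for such $\omega$, each horoball contains $F_\omega(\gamma)o$ for only finitely many $\gamma$. Otherwise the center of that horoball is $\partial F_\omega(\zeta)$ for some $\zeta\in\partial\mathbb H^2$. Choose $\gamma_io\to\zeta$ within distance $\Delta$ of the ray $[o,\zeta)$. By the Morse lemma, the points $F_\omega(\gamma_i)o$ stay within bounded distance of a geodesic ray to the center. Hence
$$\operatorname{ht}(x(\omega\gamma_i))\ge d(F_\omega(1)o,F_\omega(\gamma_i)o)-O(1)\ge\tfrac45|\gamma_i|-O(1).$$
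This contradicts (9) and proves the claim.

Now take $K_0=\{\operatorname{ht}\le2(2\Delta+1)\}$. Given a component of $\mathcal R_\omega$, consider the vertices $\gamma o$ within $\Delta$ of some point of it. Any two are joined by a chain of such vertices with consecutive distances at most $2\Delta+1$. By (8), their images $F_\omega(\gamma)o$ lie at depth more than $2(2\Delta+1)$ in horoballs. By Lemma 2, consecutive images are at most $\frac65(2\Delta+1)$ apart.

So all these images lie in one horoball. By the claim there are finitely many such vertices, and the component is bounded. This proves (b), and Proposition 7 completes the proof. ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

We may assume $\varepsilon\le1/5$.

**A Zariski-dense model.** Write $\ker\operatorname{ad}\mathsf h=\mathbb R\mathsf h\oplus\mathfrak m$, where $\mathfrak m$ is the Lie algebra of a compact group. Take the genus $J$ large enough to choose a spanning set $\mathsf m_2,\dots,\mathsf m_J$ of $\mathfrak m$. For $i\ge2$, choose $c_i\in\iota(\mathrm{PSL}_2(\mathbb R))$ with $\rho_0(b_i)\in c_i\exp(\mathbb R\mathsf h)c_i^{-1}$. Put
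$$\rho(a_i)=c_i\exp(t\mathsf m_i)c_i^{-1}\,\rho_0(a_i)\qquad(i\ge2),$$
and let $\rho=\rho_0$ on the other generators.

The inserted factor commutes with $\rho_0(b_i)$, so each commutator $[a_i,b_i]$ has the same image as before. Thus $\rho$ is a homomorphism. It is flexible, since it agrees with $\rho_0$ on $a$ and $b$.

Choose $t$ so small that $\rho$ is $\varepsilon$-close. Avoiding countably many values of $t$, we can also arrange, by Kronecker's theorem, that $\exp(t\mathsf m_i)$ generates a dense subgroup of the torus $\overline{\exp(\mathbb R\mathsf m_i)}$ for each $i$.

The nonelementary group $\langle a,b\rangle$ is Zariski dense in $\mathrm{PSL}_2(\mathbb R)$. So the Zariski closure of $\rho(\pi)$ contains $\iota(\mathrm{PSL}_2(\mathbb R))$, hence each $\exp(t\mathsf m_i)$, hence each $\exp(\mathbb R\mathsf m_i)$. Its Lie algebra is therefore an $\mathfrak{sl}_2$-submodule of $\mathfrak g$ containing the zero weight space. All weights are even, so this submodule is $\mathfrak g$. Thus $\rho(\pi)$ is Zariski dense.

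**Density survives perturbation.** For distinct $\xi,\xi'\in\partial\mathbb X$, let $\mathsf t(\xi,\xi')\in\mathfrak g$ generate the unit-speed transvections along the geodesic from $\xi$ to $\xi'$. This map is continuous and $G$-equivariant. For small $U$ and a $U$-perturbation $F$ of $\rho$, put
$$\mathfrak s(F)=\operatorname{span}\{\mathsf t(\partial F(\zeta),\partial F(\zeta')):\zeta\ne\zeta'\in\partial\mathbb H^2\}.$$
The space $\mathfrak s(\rho)$ is nonzero and $\operatorname{Ad}\rho(\pi)$-invariant. By Zariski density and simplicity it equals $\mathfrak g$. Fix finitely many pairs $(\zeta,\zeta')$ whose vectors span it.

As $U$ shrinks, the normalized maps $F(1)^{-1}F$ converge pointwise to $\rho$, by (1). They are uniform quasi-isometric embeddings, by Lemma 2. By the Morse lemma, their boundary values at each chosen point converge to those of $\partial\rho$, uniformly in $F$. Spanning is an open condition. So for sufficiently small $U$, every $U$-perturbation $F$ has $\mathfrak s(F)=\mathfrak g$ and satisfies the estimate of Lemma 2.

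By Theorem 3 we can take such an $F$ to be $\Gamma$-periodic, with homomorphism $\varphi:\pi'\to\Gamma$. Lemma 2 gives the inequalities of Theorem A with $p=F(1)o$. In particular, $\varphi$ is injective and its image is convex cocompact.

Let $\mathfrak l$ be the Lie algebra of the Zariski closure of $\varphi(\pi')$. Let $1\ne\gamma\in\pi'$ have fixed points $\gamma^\pm$. Then $\varphi(\gamma)$ is loxodromic with fixed points $\partial F(\gamma^\pm)$. A real algebraic group contains the hyperbolic Jordan component of each of its elements, together with the one-parameter group through that component. Hence
$$\mathsf t(\partial F(\gamma^-),\partial F(\gamma^+))\in\mathfrak l.$$
The pairs $(\gamma^-,\gamma^+)$ are dense in $\partial\mathbb H^2\times\partial\mathbb H^2$, because $\pi'$ is cocompact. Therefore $\mathfrak l\supset\mathfrak s(F)=\mathfrak g$, and $\varphi(\pi')$ is Zariski dense. ∎

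### Proof of Theorem B

By Lemma 1 and Theorem 3, $\rho_0$ has a $\Gamma$-periodic $U$-perturbation $F$ for every $U$. We show that the associated homomorphism $\varphi$ is injective when $U$ is small.

Choose coordinates with $o=i$, and put $d_t=\operatorname{diag}(e^{t/2},e^{-t/2})$, so that $\iota(d_t)=\exp(t\mathsf h/2)$. Give $\mathfrak g$ an inner product for which the eigenspaces of $\operatorname{ad}\mathsf h$ are orthogonal. Let $v^+$ denote the component of $v$ in the top eigenspace. The top eigenvalue is at least $2$ and exceeds the others by at least $2$. So there is a neighborhood $E$ of $1$ such that, for $u\in E$ and $t\in[1,2]$, the map $\operatorname{Ad}(u\,\iota(d_t))$ preserves the cone $\{\|v-v^+\|\le\|v^+\|\}$ and at least doubles $\|v^+\|$ on it.

Let $|\gamma|\ge1$. Write $\gamma=k\,d_{nt}\,k'$, where $k,k'$ fix $o$, $t\in[1,2]$ and $n\ge|\gamma|/2$ is an integer. Since $\pi$ is cocompact, we can write $k\,d_{jt}=\gamma_jc_j$ with $\gamma_j\in\pi$, $\gamma_0=1$, $\gamma_n=\gamma$, and all $c_j$ in a fixed compact set. The elements $\gamma_j^{-1}\gamma_{j+1}=c_jd_tc_{j+1}^{-1}$ lie in a fixed finite set. So by (1), for $U$ small independently of $\gamma$,
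$$F(\gamma_j)^{-1}F(\gamma_{j+1})=\iota(c_j)\,u_j\,\iota(d_t)\,\iota(c_{j+1})^{-1}\quad\text{with }u_j\in E.$$
Multiplying these identities and using the cone gives
$$\|\operatorname{Ad}(F(1)^{-1}F(\gamma))\|\ge c\,2^{|\gamma|/2}$$
for a constant $c>0$. For $\gamma\in\ker\varphi$ we have $F(\gamma)=F(1)$. So the kernel is finite, hence trivial, and $\varphi(\pi')$ is a surface subgroup of $\Gamma$. ∎

## References

[BC] M. Baker, D. Cooper, *Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces*, arXiv:1408.4691.

[BE] B. Bowditch, D. Epstein, *Natural triangulations associated to a surface*, Topology 27 (1988).

[Bo] L. Bowen, *Free groups in lattices*, Geom. Topol. 13 (2009).

[CF] D. Cooper, D. Futer, *Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds*, Geom. Topol. 23 (2019).

[CLR] D. Cooper, D. Long, A. Reid, *Essential closed surfaces in bounded 3-manifolds*, J. Amer. Math. Soc. 10 (1997).

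[Do] S. Douba, *A hyperbolic lattice in each dimension with Zariski-dense surface subgroups*, arXiv:2207.04255.

[EZ] S. Edelman-Muñoz, M. Zshornack, *Thin surface subgroups of non-uniform arithmetic lattices in $\mathrm{SO}^+(n,1)$*, arXiv:2605.11129.

[GR] H. Garland, M. S. Raghunathan, *Fundamental domains for lattices in ($\mathbb R$-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).

[Ha] U. Hamenstädt, *Incompressible surfaces in rank one locally symmetric spaces*, Geom. Funct. Anal. 25 (2015).

[HRW] X. H. Han, Z. Rao, J. Wan, *Counting surface subgroups in cusped hyperbolic 3-manifolds*, arXiv:2602.20098.

[JM] D. Johnson, J. Millson, *Deformation spaces associated to compact hyperbolic manifolds*, in Discrete Groups in Geometry and Analysis, Birkhäuser, 1987.

[KLM] J. Kahn, F. Labourie, S. Mozes, *Surface groups in uniform lattices of some semi-simple groups*, Acta Math. 232 (2024).

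[KM] J. Kahn, V. Marković, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012).

[KR] J. Kahn, Z. Rao, *Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$*, J. Topol. 19 (2026).

[KW] J. Kahn, A. Wright, *Nearly Fuchsian surface subgroups of finite covolume Kleinian groups*, Duke Math. J. 170 (2021).

[LY] Q. Luo, C. Yu, *Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb R)$*, arXiv:2612.11594.

[MZ] J. Masters, X. Zhang, *Closed quasi-Fuchsian surfaces in hyperbolic knot complements*, Geom. Topol. 12 (2008).

[Wo] D. Woodhouse, *Revisiting Leighton's theorem with the Haar measure*, Math. Proc. Cambridge Philos. Soc. 170 (2021).
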